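\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\vu}{\mathbf u}
\newcommand{\vh}{\mathbf h}
\newcommand{\hh}{\hat{\mathbf h}}
\newcommand{\vn}{\mathbf n}
\newcommand{\vw}{\mathbf w}
\newcommand{\vv}{\mathbf v}
\newcommand{\ve}{\mathbf e}
\newcommand{\hJ}{\hat{\mathbf J}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\vs}{\varsigma}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\sA}{\mathsf A}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sD}{\mathsf D}
\newcommand{\sI}{\mathsf I}
\newcommand{\sJ}{\mathsf J}
\newcommand{\cc}{\mathsf c}
\newcommand{\fn}{\mathfrak n}
\newcommand{\jp}[1]{\langle #1\rangle}
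\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Plasma-vacuum interfaces with collinear fields]{Well-posedness of the incompressible plasma-vacuum interface problem without the non-collinearity condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the plasma-vacuum interface problem for three dimensional ideal incompressible magnetohydrodynamics, with an arbitrary vacuum magnetic field and no surface tension, is locally well-posed for sufficiently regular data if the Rayleigh-Taylor sign condition holds at the points where the two magnetic fields are collinear. This is the incompressible case of a conjecture of Trakhinin. The stability condition that we actually use is weaker, and it allows both classical conditions to fail at the same point.
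\end{abstract}

\maketitle

\section{Introduction}

\subsection{Presentation of the problem}

The plasma-vacuum interface problem describes a perfectly conducting fluid which is separated from a wall by a magnetized vacuum. We study it in the periodic slab used in \cite{ST,SWZ}. Let $\Omega=\T^2\times(-1,1)$ and $\Gamma^\pm=\T^2\times\{\pm1\}$. The interface $\Gamma_f=\{x_3=f(t,x')\}$ divides $\Omega$ into the plasma region $\Omega_f^-$ below it and the vacuum region $\Omega_f^+$ above it. Its upward unit normal is $\vn$. The velocity $\vu$, the magnetic field $\vh$ and the total pressure $p$ solve
\begin{equation}\label{mhd}
\left\{\begin{aligned}
&\p_t\vu+\vu\cdot\nabla\vu-\vh\cdot\nabla\vh+\nabla p=0,\\
&\p_t\vh+\vu\cdot\nabla\vh-\vh\cdot\nabla\vu=0,\qquad \dv\vu=\dv\vh=0
\end{aligned}\right.\qquad\text{in }\Omega_f^-.
\end{equation}
The vacuum field $\hh$ is driven by a given surface current $\hJ$:
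\begin{equation}\label{vac}
\dv\hh=0,\ \curl\hh=0\ \text{ in }\Omega_f^+,\qquad \hh\cdot\vn=0\ \text{ on }\Gamma_f,\qquad \hh\times\ve_3=\hJ\ \text{ on }\Gamma^+.
\end{equation}
The remaining boundary and initial conditions are
\begin{gather}
\p_tf=\vu\cdot(-\nabla f,1),\quad \vh\cdot\vn=0,\quad p=\tfrac12|\hh|^2\ \text{ on }\Gamma_f,\qquad u_3=h_3=0\ \text{ on }\Gamma^-,\label{bc}\\
(f,\vu,\vh)|_{t=0}=(f_0,\vu_0,\vh_0).\label{ic}
\end{gather}
The data are subject to the compatibility conditions
\begin{equation}\label{comp}
\begin{gathered}
\dv\vu_0=\dv\vh_0=0,\qquad \vh_0\cdot\vn=0\ \text{ on }\Gamma_{f_0},\qquad u_{03}=h_{03}=0\ \text{ on }\Gamma^-,\\
\p_1\hat J_1+\p_2\hat J_2=0,\qquad \hat J_3=0 .
\end{gathered}
\end{equation}
At each time $\hh$ is determined by \eqref{vac}, and $p$ by
\begin{equation}\label{pres}
\Delta p=\tr(\nabla\vh)^2-\tr(\nabla\vu)^2\ \text{ in }\Omega_f^-,\qquad p=\tfrac12|\hh|^2\ \text{ on }\Gamma_f,\qquad \p_3p=0\ \text{ on }\Gamma^-.
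\end{equation}

\subsection{Backgrounds}

Two stability conditions go back to Trakhinin \cite{T10}. They are the non-collinearity condition
\begin{equation}\label{NC}
|\vh\times\hh|>0\quad\text{on }\Gamma_f
\end{equation}
and the Rayleigh-Taylor sign condition
\begin{equation}\label{RT}
a:=-\p_{\vn}\big(p-\tfrac12|\hh|^2\big)>0\quad\text{on }\Gamma_f.
\end{equation}

Under \eqref{NC}, the compressible problem was solved by Secchi and Trakhinin \cite{ST}, and the linearized incompressible problem by Morando, Trakhinin and Trebeschi \cite{MTT}. Sun, Wang and Zhang \cite{SWZ} proved that \eqref{mhd}--\eqref{ic} is well-posed under \eqref{NC} in $H^s$, for integers $s\ge3$. Liu and Xin \cite{LX} extended this to interfaces that are not graphs and treated surface tension. See \cite{LL} for two dimensions.

Under \eqref{RT}, a priori estimates were studied in \cite{HL,Hao}. Existence is known when $\hh\equiv0$, by Gu and Wang \cite{GW}, and in that case at low regularity by Ifrim, Pineau, Tataru and Taylor \cite{IPTT} and by Hao and Yang \cite{HY}. Gu \cite{Gu} treated axially symmetric flows with a vacuum field.

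Trakhinin \cite{T16} showed that the problem with frozen coefficients is ill-posed exactly when both conditions fail. He conjectured, in the compressible setting, that the nonlinear problem is well-posed whenever \eqref{RT} holds at all points where \eqref{NC} fails. For incompressible flows with $\hh\not\equiv0$, even the case in which \eqref{RT} holds everywhere is listed as open in \cite{SWZ,T20,LX}.

\subsection{Main result}

For a vector $\xi$ tangent to $\Gamma_f$, set
\begin{equation}\label{alpha}
\al_\pm(\xi)=\xi\cdot\big(\p_t\hh+(\vu\pm\vh)\cdot\nabla\hh-\hh\cdot\nabla(\vu\pm\vh)\big).
\end{equation}
At $t=0$ these quantities are determined by the data, since $\p_t\hh$ is found by differentiating \eqref{vac}. Our stability condition is the following.
\begin{itemize}
\item[(S)] At every point of $\Gamma_f$, and for every unit tangent vector $\xi$ with $\vh\cdot\xi=\hh\cdot\xi=0$,
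\[
\al_+\al_->0\qquad\text{or}\qquad a+\sqrt{|\al_+\al_-|}>0 .
\]
\end{itemize}

\begin{theorem}\label{main}
There are an integer $k_0$, and for each $k\ge k_0$ an integer $s=s(k)$, with the following property. Assume that
\[
f_0\in H^{s+\frac12}(\T^2),\quad |f_0|<1,\quad \vu_0,\vh_0\in H^s(\Omega_{f_0}^-),\quad \hJ\in H^s((0,T_0)\times\T^2)
\]
satisfy \eqref{comp}, and that \textup{(S)} holds at $t=0$. Then for some $T\in(0,T_0)$ the system \eqref{mhd}--\eqref{ic} has a unique solution on $[0,T]$ such that $f,\vu,\vh,\hh$ are $C^k$ in space and time up to the boundary. This solution satisfies \textup{(S)} on $[0,T]$.

The time $T$ can be taken independent of $k$ and uniform for data in an $H^{s(k_0)}$ neighborhood of the given ones. In particular, smooth data give smooth solutions. In the Lagrangian coordinate, the solution map is continuous from $H^{s(k)}$ to $C^k$.
\end{theorem}

\begin{remark}\upshape
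Condition (S) is void where $\vh\times\hh\ne0$, and it holds where $a>0$. Hence the theorem covers \eqref{NC}, \eqref{RT} and the mixed condition conjectured in \cite{T16}. Nothing is assumed about the set on which the fields are collinear or vanish.
\end{remark}

\begin{remark}\upshape
Condition (S) is strictly weaker than the mixed condition. Take
\[
f_0=0,\quad \vu_0=(\sin x_2,\sin x_1,0),\quad \vh_0=\ve_1,\quad \hJ=(\ve_1+\varkappa t\,\ve_2)\times\ve_3 .
\]
At $t=0$ we find $\hh=\vh=\ve_1$, $\p_t\hh=\varkappa\ve_2$, and
\[
a=\sqrt2\tanh(\sqrt2)\cos x_1\cos x_2,\qquad \al_\pm(\ve_2)=\varkappa-\cos x_1 .
\]
The fields are collinear everywhere and $a$ changes sign, but (S) holds for $\varkappa>1$. Thus the ill-posedness of the frozen coefficient problem need not pass to the nonlinear problem.
\end{remark}

\begin{remark}\upshape
Our solutions lose derivatives with respect to the data. When \eqref{NC} holds everywhere, \cite{SWZ} therefore gives better regularity. We do not prove that \textup{(S)} is necessary.
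\end{remark}

Let us explain the proof. As in \cite{SWZ,LX}, the main object is a second order equation on the interface. The normal displacement $\psi$ in the linearized problem solves
\begin{equation}\label{model}
(D_t+\vh\cdot\nabla)(D_t-\vh\cdot\nabla)\psi-(\hh\cdot\nabla)^2\psi+a|D|\psi=\text{lower order terms},
\end{equation}
where $D_t=\p_t+\vu\cdot\nabla$. The two fields $D_t\pm\vh\cdot\nabla$ commute with each other, and $\al_\pm$ are the symbols of their commutators with $\hh\cdot\nabla$. Without \eqref{NC}, the energy does not control these commutators; this obstruction is pointed out in \cite{LX}. The equation $\ddot\psi+(t^2\lambda^2+\lambda)\psi=0$ suggests a remedy. Its energy grows by a factor of order $\lambda^{1/2}$ on $[0,1]$, but the energy divided by the frequency keeps its size.

Accordingly, we lower the energy norm by half a time derivative. We regard \eqref{model} as a Klein-Gordon equation, and we estimate the charges of its positive and negative frequency parts. The two parts are separated in a Lorentz frame that depends on $\al_\pm$. Up to negligible errors they interact only where $\al_+\al_->0$, and there we control the interaction by a Morawetz type multiplier and a multiplier built from Weber's equation.

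In the language of weakly hyperbolic equations, (S) says that each double characteristic of \eqref{model} is effectively hyperbolic or satisfies the strict Ivrii-Petkov-H\"ormander condition \cite{IP,H77}. Here the spectral type may change in an arbitrary way. Such transitions are a known difficulty \cite{BN}. The closest result we know is that of Nishitani \cite{N}, who obtains well-posedness in Gevrey classes for a transition across a submanifold of codimension one.

Sections \ref{s2} and \ref{s3} introduce the Lagrangian formulation and linearize it. Section \ref{s4} contains the key estimate. In Section \ref{s5} we deduce tame estimates for the linearized system. Section \ref{s6} carries out a Nash-Moser iteration, and Section \ref{s7} completes the proof.

\section{Lagrangian coordinate and Dirichlet-Neumann operators}\label{s2}

Let $\cO=\T^2\times(-1,0)$ and $\Sigma=\{y_3=0\}\simeq\T^2$. We parametrize the initial plasma region by $\eta_0(y)=(y',y_3+(1+y_3)f_0(y'))$ and set
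\[
\vh_*=(\nabla_y\eta_0)^{-1}(\vh_0\circ\eta_0),\qquad X=\vh_*\cdot\nabla_y,\qquad \Box=\p_t^2-X^2 .
\]
The field $X$ is independent of time and tangent to $\p\cO$. If $\eta$ is the flow of $\vu$ with $\eta(0)=\eta_0$, then the induction equation says that $\vh\circ\eta=X\eta$; compare \cite{GW}.

A \emph{state} on $[0,T_1]$ is a smooth triple $\pi=(\eta,\vh_*,\hJ)$ of the following kind. The field $\vh_*$ is independent of $t$ and tangent to $\p\cO$. The current $\hJ$ satisfies \eqref{comp}. The map $\eta(t)$ is a diffeomorphism of $\overline\cO$ onto some $\overline{\Omega_f^-}$, with $\eta-\mathrm{id}$ periodic and $\eta_3=-1$ on $y_3=-1$. We parametrize the vacuum by
\[
\hat\eta(y)=y+(1-y_3)\big(\eta(y',0)-(y',0)\big),\qquad 0\le y_3\le1 .
\]
A state determines $\vu=\p_t\eta\circ\eta^{-1}$ and $\vh=X\eta\circ\eta^{-1}$. It then determines $\hh,p,a,\al_\pm$ through \eqref{vac}, \eqref{pres}, \eqref{RT} and \eqref{alpha}. Here $\hh$ is a constant horizontal vector plus the gradient of the solution of a mixed Dirichlet-Neumann problem.

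From now on we identify functions with their pull-backs. Thus $\p_t$ is taken at fixed $y$, while $\nabla$ and $\Delta$ remain Eulerian. On $\Sigma$ let $\sY=\hh\cdot\nabla$. Then $i\al_\pm$ is the symbol of $[\p_t\pm X,\sY]$. Put
\begin{equation}\label{mu}
\mu=\sqrt{\max(\al_+\al_-,0)},\qquad \bar\mu=\sqrt{\max(-\al_+\al_-,0)} .
\end{equation}
By compactness, (S) holds if and only if, for some $M$ and all covectors $\xi$,
\begin{equation}\label{SM}
a|\xi|_\Gamma+\bar\mu+M\big(\mu+|\vh\cdot\xi|+|\hh\cdot\xi|\big)\ge|\xi|/M .
\end{equation}
Here $|\xi|_\Gamma$ is the length in the metric of the interface.

We write $|\cdot|_k$ for the $C^k$ norm in $(t,y)$. The letter $r$ denotes a large absolute integer, which we raise finitely many times.

\begin{definition}
A state is \emph{admissible} with constant $M$ if \eqref{SM} holds on $[0,T_1]$, $|\pi|_r\le M$, $|f|\le1-1/M$, and $f,\eta^{-1},\hat\eta^{-1}$ are bounded by $M$ in $C^1$.
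\end{definition}

Constants may depend on $M$ and $T_1$. Let $\fn_k=1+|\pi|_{k+r}$. Interpolation gives $\fn_i\fn_j\le C\fn_{i+j}$, and elliptic estimates give $|\hh|_k+|p|_k\le C_k\fn_k$.

Let $\cH\psi$ be the harmonic extension of $\psi$ to $\Omega_f^-$ with $\p_3\cH\psi=0$ on $\Gamma^-$. Let $\hat\cH\psi$ be its harmonic extension to $\Omega_f^+$ that vanishes on $\Gamma^+$. We write $\Delta^{-1}$ for the inverse of $\Delta$ in $\Omega_f^-$ with zero Dirichlet data on $\Gamma_f$ and zero Neumann data on $\Gamma^-$. With $\Pi\psi=\int_\Sigma\psi\,dy'$, define
\begin{gather*}
\cN=\p_{\vn}\cH,\qquad \hat\cN=-\p_{\vn}\hat\cH,\qquad \mathcal E=\nabla\cH(\cN+\Pi)^{-1},\\
\mathcal A\psi=a\psi-\sY\hat\cN^{-1}\dv_\Gamma(\psi\hh),\qquad \sA=\cN\mathcal A .
\end{gather*}
Both $\hat\cN$ and $\cN+\Pi$ are invertible. Since $\cN+\Pi$ preserves the constant functions, $\mathcal E\cN=\nabla\cH$.

Let $Z^\beta$ denote products of the commuting fields $\p_t,\p_{y_1},\p_{y_2}$ and $y_3(1+y_3)\p_{y_3}$. The last one acts as zero on $\Sigma$. Note that $X$ is a combination of these fields with smooth coefficients. A family of operators $B(t)$ between two Sobolev spaces is called \emph{tame} if, for every $k\ge0$, each $k$-fold commutator of $B$ with these fields and $X$ has norm at most $C_k\fn_k$.

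\begin{lemma}\label{tame}
The operators $\Delta^{-1}:L^2(\cO)\to H^2(\cO)$, $\mathcal E:H^{1/2}(\Sigma)\to H^1(\cO)$ and $\sA:H^{5/2}(\Sigma)\to H^{1/2}(\Sigma)$ are tame.
\end{lemma}
\begin{proof}
The fields are tangent to the boundary. On the vacuum side we use $\p_t,\p_{y_1},\p_{y_2}$ and extend $X|_\Sigma$ independently of $y_3$. Hence differential operators and their traces are tame when the coefficients are bounded in $C^k$ by $C_k\fn_k$. Products of tame operators are tame because $\fn_i\fn_j\le C\fn_{i+j}$. So are uniformly bounded inverses, because $[Z,B^{-1}]=-B^{-1}[Z,B]B^{-1}$. The three operators are built in this way from elliptic boundary value problems.
\end{proof}

Let $\Psi^j$ denote the pseudodifferential operators of order $j$ on $\Sigma$, and let $\Lambda=(1-\Delta_{y'})^{1/2}$. We use the classical fact that $\cN,\hat\cN\in\Psi^1$ have principal symbol $|\xi|_\Gamma$ \cite[Chapter 7]{Tay}. Each seminorm of their symbols, and of the time derivatives of these, is controlled by finitely many derivatives of $\eta$.

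\begin{lemma}\label{struct}
We have $\sA=-\sY^2+m(t,y',D)+B\sY+B'$ with $m=a|\xi|_\Gamma$ and $B,B'\in\Psi^0$.
\end{lemma}
\begin{proof}
Since $\cN\hat\cN^{-1}-1$ and $[\sY,\hat\cN^{-1}]$ belong to $\Psi^{-1}$, we have $\cN\sY\hat\cN^{-1}-\sY\in\Psi^0$. Moreover $\dv_\Gamma(\psi\hh)=\sY\psi+\psi\dv_\Gamma\hh$.
\end{proof}

\section{Reformulation of the problem}\label{s3}

Following Lindblad \cite{Lin}, we drop the volume constraint and keep \eqref{pres} as the definition of $p$. The problem becomes
\begin{equation}\label{Phi}
\Phi(\eta):=\Box\eta+\nabla p=0,\qquad \eta(0)=\eta_0,\quad \p_t\eta(0)=\vu_0\circ\eta_0 .
\end{equation}
The third component of $\Phi(\eta)$ vanishes on $y_3=-1$. Elliptic estimates for \eqref{vac}, \eqref{pres} and their variations give an integer $d\ge r$ such that
\begin{equation}\label{Phiest}
|\Phi(\eta)|_k\le C_k(1+|\pi|_{k+d}),\quad |\Phi'(\eta)\vw|_d\le C|\vw|_{2d},\quad |\Phi''(\eta)(\vw,\vw)|_d\le C|\vw|_{2d}^2 ,
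\end{equation}
where $C$ depends on $|\pi|_{2d}$.

\subsection{The linearized equation}

Let $\vw$ be a variation of $\eta$ with $w_3=0$ on $y_3=-1$, and let $\psi=\vw\cdot\vn|_\Sigma$. The Eulerian variations of $\vu$ and $\vh$ are
\[
\delta\vu=\p_t\vw-\vw\cdot\nabla\vu,\qquad \delta\vh=X\vw-\vw\cdot\nabla\vh .
\]
The field $\delta\hh$ is free of curl and divergence, and its tangential part vanishes on $\Gamma^+$. Hence $\delta\hh=\nabla\hat\cH\varphi$ for some $\varphi$. Varying $\hh\cdot\vn=0$ gives
\[
\delta\hh\cdot\vn=\hh\cdot\nabla\psi-\psi\,\vn\cdot\p_{\vn}\hh=\dv_\Gamma(\psi\hh),
\]
so that $\varphi=-\hat\cN^{-1}\dv_\Gamma(\psi\hh)$. Varying the pressure balance gives $\delta p=a\psi+\hh\cdot\delta\hh=\mathcal A\psi$ on $\Sigma$. With $\sD=(1,\p_t,X)$, the equation $\Phi'(\eta)\vw=G$ therefore reads
\begin{equation}\label{lin1}
\Box\vw+\nabla\cH\mathcal A\psi=G_1:=G-\mathcal B\sD\vw ,
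\end{equation}
where
\[
\mathcal B\sD\vw=\vw\cdot\nabla\nabla p+2\nabla\Delta^{-1}\tr(\nabla\vh\nabla\delta\vh-\nabla\vu\nabla\delta\vu).
\]
By Lemma \ref{tame}, $\mathcal B$ is tame on $H^1(\cO)$.

\subsection{Evolution of the normal displacement}

The normal trace of \eqref{lin1} is
\begin{equation}\label{lin2}
\Box\psi+\sA\psi=g_1:=\big(\vn\cdot G_1+[\Box,\vn\cdot]\vw\big)\big|_\Sigma .
\end{equation}
We now treat $\vw$ and $\psi$ as independent unknowns, and set $\vv=\vw-\mathcal E\psi$. Since $\mathcal E\sA=\nabla\cH\mathcal A$, we get
\[
\Box\vv=G_1-\mathcal Eg_1-[\Box,\mathcal E]\psi .
\]
If $B$ is tame, then $[\Box,B]$ is a tame operator composed with $\sD$. Thus \eqref{lin1}--\eqref{lin2} is equivalent to a system
\begin{equation}\label{sys}
\mathbf PU=\mathbf B\sD U+\mathbf CG,\qquad U=(\vv,\psi),\quad \mathbf P=\mathrm{diag}(\Box,\Box+\sA),
\end{equation}
in the space $E=H^1(\cO)\times H^{1/2}(\Sigma)$. The operators $\mathbf B:E^3\to E$ and $\mathbf C:H^1(\cO)\to E$ are tame.

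Conversely, let $(\vw,\psi)$ be a smooth solution of \eqref{lin1}--\eqref{lin2} that vanishes for $t\le0$, and suppose that $G_3=0$ on $y_3=-1$. Then
\[
\Box(\psi-\vw\cdot\vn)=0\ \text{ on }\Sigma,\qquad \Box w_3+(\p_3^2p)w_3=0\ \text{ on }y_3=-1 .
\]
Since $\Box=(\p_t+X)(\p_t-X)$, both quantities vanish. Hence $\Phi'(\eta)\vw=G$.

\section{A semiclassical estimate}\label{s4}

This section is independent of the previous ones. Let $\ell,m$ be real functions of $(t,z,y,\xi)\in\R^2\times\T^2\times\R^2$ that are bounded with all derivatives. Put $\al_\pm=-(\p_t\pm\p_z)\ell$, define $\mu,\bar\mu$ by \eqref{mu}, and assume that
\begin{equation}\label{hyp}
m+\bar\mu+M\mu\ge1/M .
\end{equation}
Let $\tau=(\tau_0,\tau_1)$ be dual to $(t,z)$, and let $\tau_\pm=\tau_0\pm\tau_1$. We denote by $\Op$ the Weyl quantization in which $\tau=\ep D_{t,z}$ and $\xi=\ep^2D_y$. Set
\[
Y=\ep^{-1}\Op(\ell),\quad V=\tau_+\tau_--m,\quad P=Y^2-\Op(V),\quad P_\ga=P+2i\ep\ga\tau_0+\ep^2\ga^2 .
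\]
Thus $P_\ga=e^{-\ga t}Pe^{\ga t}$. All norms in this section are $L^2$ norms.

\begin{proposition}\label{semi}
There is a constant $C$, and for each $\ga\ge C$ an $\ep_0>0$, such that
\[
\|\jp\tau^{1/2}\phi\|+\|\jp\tau^{-1/2}Y\phi\|\le\frac{C}{\ep\ga}\|\jp\tau^{-1/2}P_\ga\phi\|
\]
for $\ep\le\ep_0$ and $\phi\in H^\infty(\R^2;L^2(\T^2))$. The constants depend on $\ell,m$ only through $M$ and bounds for finitely many derivatives.
\end{proposition}

Let $F=\ep^{-1}P_\ga\phi$ and $N^2=\|\jp\tau^{1/2}\phi\|^2+\|\jp\tau^{-1/2}Y\phi\|^2$. We normalize $\phi$ by $N+\|\jp\tau^{-1/2}F\|=1$. We fix $\ga$ and let $\ep\to0$. The symbols $O(\cdot)$ and $o(\cdot)$ may depend on $\ga$, but the constants $c,C$ do not. It suffices to prove that
\begin{equation}\label{goal}
\ga N^2\le C\cR,\qquad\text{where }\cR=N+o(1).
\end{equation}

\subsection{Multiplier identities}

Let $S^j$ be the class of symbols whose derivatives are bounded by $C\jp\tau^{j-i}$, where $i$ is the number of $\tau$-derivatives. We use the Weyl calculus, the sharp G\aa rding inequality for systems and the scalar Fefferman-Phong inequality \cite[Chapter 18]{H}, with Planck constant $\ep$. They require only a fixed number of derivatives of the symbols.

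In this calculus, $i[\Op A_1,\Op A_2]=\ep\Op\{A_1,A_2\}+O(\ep^3)$, and the symmetrized product is $\Op(A_1A_2)+O(\ep^2)$. The $(y,\xi)$-part of the bracket carries an extra factor $\ep$. For $A\in S^j$ put
\[
\dot A=\{\ell,A\},\qquad A'=(\al_+\p_{\tau_+}+\al_-\p_{\tau_-})A .
\]
Then $\dot A-A'\in\ep S^j$ and $i[Y,\Op A]=\Op\dot A+O(\ep^2)$.

A \emph{form} is an expression $Q=A_1|u|^2+\re(A_0u\bar v)+A_{-1}|v|^2$ in $(u,v)\in\mathbb C^2$, with $A_j\in S^j$ and $A_{\pm1}$ real. Its value is
\[
[Q]=\jp{\Op(A_1)\phi,\phi}+\re\jp{\Op(A_0)\phi,Y\phi}+\jp{\Op(A_{-1})Y\phi,Y\phi}.
\]
For $E_0=\jp\tau|u|^2+\jp\tau^{-1}|v|^2$ we have $[E_0]=N^2$. By G\aa rding's inequality, $Q\ge0$ implies $[Q]\ge-C\ep N^2$.

For real $A\in S^0$ and $\theta\in S^{-1}$ define
\[
\sI(A)=\dot A|u|^2+2A\im(u\bar v),\qquad \sJ(\theta)=\theta(|v|^2-V|u|^2)+\dot\theta\im(u\bar v).
\]
Moving one factor $Y$ across the scalar product gives
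\begin{equation}\label{null}
[\sI(A)]=O(\ep^2),\qquad [\sJ(\theta)]=\re\jp{P\phi,\Op(\theta)\phi}+O(\ep^2).
\end{equation}
We have $P\phi=\ep F-2i\ep\ga\tau_0\phi-\ep^2\ga^2\phi$, and the middle term contributes only $O(\ep^2)$ to this real part. Hence the forms
\[
\sI_0(A)=A'|u|^2+2A\im(u\bar v),\qquad \sJ_0(\theta)=\theta(|v|^2-V|u|^2)-\tfrac12\theta''|u|^2
\]
satisfy
\begin{equation}\label{null0}
|[\sI_0(A)]|+|[\sJ_0(\theta)]|\le C\ep\cR .
\end{equation}

Let $S\in S^0$ and $g\in S^{-1}$ be real, and let $\mathsf M=\Op S+\frac12(Y\Op g+\Op g\,Y)$. Then
\begin{equation}\label{comm}
2\ep\im\jp{F,\mathsf M\phi}=\jp{i[P,\mathsf M]\phi,\phi}+4\ep\ga\re\jp{\tau_0\phi,\mathsf M\phi}.
\end{equation}
Up to an error bounded by $C\ep N^2$, the commutator term equals
\[
\big[2S'\re(u\bar v)+2g'|v|^2+(gV'-\tfrac12g''')|u|^2\big].
\]
We subtract $[\sJ_0(2g')]$ and obtain
\begin{equation}\label{master}
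[\mathsf K(S,g)]+4\ep\ga[\mathsf G(S,g)]\le C\ep\cR,
\end{equation}
where
\begin{gather*}
\mathsf K(S,g)=2S'\re(u\bar v)+(\mathcal Tg)|u|^2,\qquad \mathcal Tg=\tfrac12g'''+2Vg'+V'g,\\
\mathsf G(S,g)=\tau_0\big(S|u|^2+g\re(u\bar v)\big).
\end{gather*}

\subsection{The region $\al_+\al_->0$}

We first construct the classical non-oscillating amplitude of Weber's equation, with the properties that we need.

\begin{lemma}\label{weber}
There is a smooth positive function $\rho(x,\nu)$ on $\R^2$ such that
\begin{equation}\label{rho}
\rho_{xxx}+4(x^2-\nu)\rho_x+4x\rho=0,\qquad (x^2-\nu)\rho^2+\tfrac12\rho\rho_{xx}-\tfrac14\rho_x^2=1 .
\end{equation}
It satisfies $\rho_x(0,\nu)\ne0$, and $|\p_x^i\p_\nu^j\rho|\le C_{ij}x^{-1-i-2j}$ for $x>4|\nu|^{1/2}$.
\end{lemma}
\begin{proof}
For $\nu\in\mathbb C$, let $w(s)$ be the entire solution of $w_{ss}+w_s/s+(s^2/4-\nu)w=0$ with $w(0)=1$. For $s>0$, the logarithmic derivative of $|w|^2+|w_s|^2/(s^2/4+|\nu|)$ is at most $2|\nu|^{1/2}$. Hence $|w(s)|\le e^{|\nu|^{1/2}s}$, and
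\[
\rho=\int_0^\infty e^{-xs}w(s)\,ds
\]
is holomorphic for $\re x>|\nu|^{1/2}$, where it is bounded by $(\re x-|\nu|^{1/2})^{-1}$. Cauchy's inequalities give the derivative bounds. Integration by parts gives the first equation in \eqref{rho}, and this equation extends $\rho$ to all real $x$. The second expression in \eqref{rho} is a first integral. It equals $1$ because $x\rho\to1$ as $x\to+\infty$. In particular $\rho$ has no real zeros.

Suppose that $\rho_x(0,\nu)=0$. Then $\rho$ is even, so it is a symbol of order $-1$ on $\R$. Its Fourier transform $\hat\rho(k)$ therefore decays rapidly with all derivatives as $|k|\to\infty$. For $k\ne0$ it solves $\hat\rho_{kk}+\hat\rho_k/k+(k^2/4+\nu)\hat\rho=0$. This equation shows that $k^2\big(|\hat\rho_k|^2+(k^2/4+\nu)|\hat\rho|^2\big)$ is nonnegative and nondecreasing for large $k$. So $\hat\rho=0$ for $k\ne0$. As $\rho\in L^2$, we get $\rho=0$, a contradiction.
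\end{proof}

A \emph{localizer} is a nonnegative symbol $\cc\in S^0$, independent of $\ep$, which is supported in $\{\mu\ge\vs,\ |\tau|\le1/\vs\}$ for some $\vs>0$. We fix a large absolute integer $j$ and set $\omega=\mu^{j+5}\jp\tau^{-3}$.

\begin{lemma}\label{escape}
For every localizer $\cc$ and every $\vs>0$,
\begin{align}
[\cc E_0]&\le C_{\cc}\,\ep\cR,\label{esc1}\\
[\omega^2E_0]&\le\ep\big(\vs\ga N^2+C_\vs\cR\big).\label{esc2}
\end{align}
\end{lemma}
\begin{proof}
Where $\mu>0$, let $\iota=\operatorname{sgn}\al_+$ and
\[
\kappa=\frac{\al_-\tau_++\al_+\tau_-}{2\mu},\qquad \kappa_1=\frac{\al_-\tau_+-\al_+\tau_-}{2\mu}.
\]
Then $\kappa'=\mu$, $\kappa_1'=0$ and $V=\kappa^2-\kappa_1^2-m$.

\smallskip
{\bf Step 1.} Proof of \eqref{esc1}.

Put $g_\pm=\mu^{-1/2}\rho\big(\pm\kappa\mu^{-1/2},(\kappa_1^2+m)/\mu\big)$. By \eqref{rho}, each $g=g_\pm$ satisfies
\begin{equation}\label{gid}
\mathcal Tg=0,\qquad Vg^2+\tfrac12gg''-\tfrac14(g')^2=1 .
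\end{equation}
Consider the nonnegative expressions
\begin{align*}
Q_\pm&=g^{-1}\big|gv+(\iota+\tfrac i2g')u\big|^2\\
&=g|v|^2+(Vg+\tfrac12g'')|u|^2+2\iota\re(u\bar v)-g'\im(u\bar v).
\end{align*}
Since $\mathcal Tg=0$, both are constant along the solutions of $u''+Vu=0$, $v=-iu'$. At $\kappa=0$ we have $g_+=g_-$ and $g_+'=-g_-'\ne0$. So $Q_++Q_-$ is positive definite at $\kappa=0$, and therefore for every $\kappa$.

Next define
\[
\chi_\pm=\pm\chi_0(\mu)\,\chi_1\Big(\frac{C_1\pm\kappa}{\jp{\kappa_1}}\Big).
\]
Here $\chi_0\ge0$ vanishes near $0$. The function $\chi_1$ is nondecreasing, vanishes on $(-\infty,10]$ and equals $1$ near $+\infty$. Then $\chi_\pm'\ge0$, and we can choose $\chi_0,\chi_1,C_1$ so that $\chi_\pm'$ are bounded below on the support of $\cc$. For large $|\tau|$, on the support of $\chi_\pm$ we have $\pm\kappa\ge5|\kappa_1^2+m|^{1/2}$ and $\pm\kappa\ge\max(2|\kappa_1|,c|\tau|)$. Hence $\chi_\pm\in S^0$, $g_\pm$ obeys the $S^{-1}$ bounds there, and $n=\iota\tau_0\chi_\pm$ is nonnegative for large $|\tau|$.

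Dropping the index $\pm$, we compute from \eqref{gid} that
\begin{gather}
\mathsf K(\iota\chi,\chi g)+\sJ_0(\chi'g)-\sI_0(\tfrac12\chi'g')=\chi'Q,\label{w1}\\
\mathsf G(\iota\chi,\chi g)+\sJ_0(\tfrac12ng^2)=\tfrac n2|u+\iota gv|^2+\big(\tfrac n2(1-Vg^2)-\tfrac14(ng^2)''\big)|u|^2 .\label{w2}
\end{gather}
Also $\chi_+'Q_++\chi_-'Q_-\ge c\,\cc E_0$. Thus \eqref{null0}, \eqref{master} and \eqref{w1} give
\begin{equation}\label{w3}
c[\cc E_0]+4\ep\ga\sum_\pm[\mathsf G(\iota\chi_\pm,\chi_\pm g_\pm)]\le C\ep\cR .
\end{equation}
As a first consequence, $[\tilde\cc E_0]=O(\ep)$ for every localizer $\tilde\cc$.

By \eqref{gid}, the last coefficient in \eqref{w2} is $O(\jp\tau^{-3})$. So for each $\vs>0$ the right side of \eqref{w2} is at least $-(\vs+\tilde\cc)E_0$, for some localizer $\tilde\cc$. It follows that $[\mathsf G(\iota\chi_\pm,\chi_\pm g_\pm)]\ge-o(1)$. Now \eqref{w3} gives \eqref{esc1}.

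\smallskip
{\bf Step 2.} Proof of \eqref{esc2}.

By \eqref{hyp}, $m\ge1/(2M)$ where $\mu$ is positive and small. So there is a smooth $\tilde m\ge c$ with $|\tilde m-m|\le C\mu$ where $\mu>0$. Put
\[
\varrho^2=\kappa_1^2+\tilde m,\qquad R^2=\kappa^2+\varrho^2,\qquad G=C_2-1/R,
\]
with $C_2\ge1+2\sup R^{-1}$. Define
\[
g=\mu^jG\kappa R^{-2},\qquad \theta=4\mu^{j+1}G\varrho^2R^{-4},
\]
and extend both by zero to $\mu=0$. We have $c\mu\jp\tau\le R\le C\jp\tau/\mu$, and each derivative costs a fixed power of $1/\mu$. So $g$ and $\theta$ obey the required finitely many $S^{-1}$ bounds if $j$ is large.

Using $V=\kappa^2-\varrho^2+O(\mu)$, we find
\[
\mathcal Tg-\theta V-\tfrac12\theta''=2\mu^{j+1}\Big(\frac{G\varrho^2}{R^2}+\frac{\kappa^2(\kappa^2-\varrho^2)}{R^5}\Big)+O(\mu^{j+2}R^{-2}).
\]
The expression in parentheses is at least $\varrho^2R^{-2}+\kappa^4R^{-5}\ge c/R$. The error can be absorbed unless $R\le C\mu$, and then $\mu\ge c$ and $|\tau|\le C$. Since $\theta\ge c\mu^{j+1}R^{-4}$, we obtain
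\[
\mathsf K(0,g)+\sJ_0(\theta)\ge(c\,\omega-\cc)E_0
\]
for some localizer $\cc$. By \eqref{null0}, \eqref{master} and \eqref{esc1}, $[\omega E_0]\le C\ep(\ga N^2+\cR)$. Finally, for each $\vs>0$ there is a localizer $\cc_\vs$ with $\omega^2\le\vs\omega+\cc_\vs$. This proves \eqref{esc2}.
\end{proof}

\subsection{Separation of positive and negative frequencies}

Let $\delta=\ep^{c_0}$. From now on the seminorms of the symbols are allowed to be $O(\delta^{-C_0})$, and $O(\ep^{i-})$ stands for $O(\ep^i\delta^{-C_0})$. The exponent $C_0$ changes finitely many times. It depends neither on $c_0$ nor on the integer $k$ below, so we may fix $c_0>0$ with $c_0C_0\le1/10$. The errors in \eqref{null} become $O(\ep^{2-})$, and the error in G\aa rding's inequality becomes $O(\ep^{1-})$.

Let $|s|_\delta=\delta|s/\delta|_1$, where $|s|_1$ is smooth, positive, at least $|s|$, and equal to $|s|$ for $|s|\ge1$. We introduce a Lorentz frame by
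\begin{gather*}
b=\Big(\frac{|\al_-|_\delta}{|\al_+|_\delta}\Big)^{1/2},\quad B=b+\frac1b,\quad \sigma=(|\al_+|_\delta|\al_-|_\delta)^{1/2},\quad \vartheta=\frac{\al_+-\al_-}{|\al_+|_\delta+|\al_-|_\delta},\\
q_\pm=b^{\pm1}\tau_\pm,\qquad K=\tfrac12(q_++q_-),\qquad L=2\tau_1/B .
\end{gather*}
We also set
\begin{equation}\label{Theta}
\Theta^2=1+\frac{b\tau_+^2+b^{-1}\tau_-^2}{B}=1+L^2+\frac{4K^2}{B^2}=1-\tau_+\tau_-+\frac{4\tau_0K}{B},
\end{equation}
and $E=|v|^2+\Theta^2|u|^2$. Directly from these definitions,
\begin{equation}\label{sizes}
\begin{gathered}
B\mu\le B\sigma\le C,\qquad B\le C\delta^{-1/2},\\
\jp\tau+|q|\le CB\Theta,\qquad \jp{\delta\tau}\le C\Theta\le C\jp\tau .
\end{gathered}
\end{equation}
Moreover $q_\pm'=\sigma\al_\pm/|\al_\pm|_\delta$ and $L'=\sigma\vartheta$. These give the two properties for which the frame was chosen:
\begin{equation}\label{frame}
|K'|\le\mu+C\delta^{1/2},\qquad (\vartheta L)'\ge\bar\mu-C\delta^{1/2}.
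\end{equation}
Indeed, if $\min|\al_\pm|\le\delta$, then $\bar\mu\le\sigma\le C\delta^{1/2}$. Otherwise, either $|K'|=\mu$ and $\bar\mu=0$, or $K'=0$ and $\sigma\vartheta^2=\bar\mu$.

Fix $\beta\in(0,1)$ with $(1-\beta)\sup\bar\mu\le1/(2M)$, and let $\sJ_1(\theta)=\sJ(\theta)+\beta\sI(\theta\vartheta L)$. By \eqref{Theta}, the form $\sJ_1(\theta)+4B^{-1}\tau_0K\theta|u|^2$ equals
\begin{multline*}
\theta\Big(|v|^2+2\beta\vartheta L\im(u\bar v)+\big(\Theta^2-1+m+\beta\{\ell,\vartheta L\}\big)|u|^2\Big)\\
+\dot\theta\big(\im(u\bar v)+\beta\vartheta L|u|^2\big).
\end{multline*}
We have $(\vartheta L)^2\le\Theta^2-1$. By \eqref{hyp} and \eqref{frame}, $m+\beta\{\ell,\vartheta L\}\ge1/(2M)-M\mu-o(1)\Theta^2$. So there is $c_1>0$ such that, for $\theta\ge0$,
\begin{equation}\label{coer}
\sJ_1(\theta)+4B^{-1}\tau_0K\theta|u|^2\ge\big(c_1\theta-C(\mu\theta+|\dot\theta|)\Theta^{-1}\big)E .
\end{equation}

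Let $\zeta=K/\jp{\delta\tau}$. By \eqref{sizes}, we can fix $c_2>0$ so that $4B^{-1}|\tau_0K|\le\frac12c_1\Theta^2$ when $|\zeta|\le c_2$. A form supported in $\{|\zeta|\le c\}$, for some fixed $c<c_2$, is called a \emph{gap form}. Let $S$ be an odd nondecreasing smooth function of $\zeta$ which vanishes near $0$ and equals $1$ for $\zeta\ge c_2/2$.

\begin{lemma}\label{gap}
Every gap form $Q$ satisfies $[Q]=O(\ep^{1-})$. Moreover, for every $\vs>0$,
\begin{equation}\label{charge}
\ga[\tau_0S|u|^2]\le\vs\ga N^2+C_\vs\cR .
\end{equation}
\end{lemma}
\begin{proof}
Let $\varphi,\tilde\varphi$ be cutoff functions of $\zeta$, with values in $[0,1]$ and support in $(-c_2,c_2)$, such that $\tilde\varphi=1$ on the support of $\varphi$. Put $\theta=\varphi^k\jp{\delta\tau}^{-1}$. By \eqref{frame},
\[
\mu\theta+|\dot\theta|\le C(\mu+\delta^{1/2})\varphi^{k-1}\jp{\delta\tau}^{-1}.
\]
By Young's inequality, the error term in \eqref{coer} is therefore at most
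\[
\tfrac14c_1\theta E+C\tilde\varphi\,(\mu^k+\delta^{k/2})\Theta^{-k}E .
\]
We take $k$ large and use \eqref{sizes} to obtain
\begin{equation}\label{gapineq}
\tfrac14c_1\theta E\le\sJ_1(\theta)+C\tilde\varphi\,(\omega^2+\ep^2)E_0 .
\end{equation}
The form $(1-\tilde\varphi)\omega^2E_0$ is diagonal, so the Fefferman-Phong inequality gives
\begin{equation}\label{FP}
[\tilde\varphi\,\omega^2E_0]\le[\omega^2E_0]+O(\ep^{2-}).
\end{equation}
By \eqref{null}, \eqref{esc2} and G\aa rding's inequality, $[\theta E]\le O(\ep^{1-})$. A gap form satisfies $\pm Q\le C\delta^{-C_0}\theta E$ if $\varphi=1$ on its support. This proves the first assertion.

In particular, for every cutoff $\varphi$ as above,
\[
\|\jp\tau^{1/2}\Op(\varphi)\phi\|+\|\jp\tau^{-1/2}\Op(\varphi)Y\phi\|=O(\ep^{\frac12-}).
\]
This has two consequences. First, \eqref{null} gives $[\sJ_1(\theta)]=O(\ep^{\frac32-})$. Second, let $Q\ge0$ be a gap form, and choose $\varphi=1$ near its support. We may replace $(\phi,Y\phi)$ by $(\Op(\varphi)\phi,\Op(\varphi)Y\phi)$ in $[Q]$ at the cost of $O(\ep^{2-})$. So G\aa rding's inequality improves to $[Q]\ge-O(\ep^{2-})$.

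Now choose $\varphi=1$ on $[-c_2/2,c_2/2]$. Then $|\dot S||u||v|\le C\theta E$. The improved inequality, \eqref{gapineq} and \eqref{FP} give
\[
\big|[\dot S\re(u\bar v)]\big|\le C[\omega^2E_0]+o(\ep).
\]
With $\mathsf M=\Op S$, the identity \eqref{comm} reads
\[
2\ep\im\jp{F,\Op(S)\phi}=2[\dot S\re(u\bar v)]-\ep[\{V,S\}|u|^2]+4\ep\ga[\tau_0S|u|^2]+O(\ep^{2-}).
\]
The second term on the right is $O(\ep^{2-})$, because $\{V,S\}|u|^2$ is a gap form. Since $|S|\le1$, G\aa rding's inequality gives $\|\jp\tau^{1/2}\Op(S)\phi\|\le N+o(1)$. Hence \eqref{charge} follows from \eqref{esc2}.
\end{proof}

\subsection{Positivity of the charge}

\begin{lemma}\label{pos}
We have $N^2\le C[\tau_0S|u|^2]+o(1)$.
\end{lemma}
\begin{proof}
Here errors of size $o(1)$ are harmless. We may thus ignore the errors in G\aa rding's inequality, the forms $\sJ(\theta)$ and $\sJ_1(\theta)$, all gap forms, and the forms $\cc E_0$ with $\cc$ a localizer.

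Apply \eqref{coer} with $\theta=BS/(4K)\ge0$. Where $|\zeta|\ge c_2/2$, we have $\theta\ge cB/\jp q$ and $|\dot\theta|\le C(\mu+\delta^{1/2})\theta$. There the error term in \eqref{coer} can be absorbed unless $\Theta\le C\mu$. In the latter case $\mu\ge c$, $B\le C$ and $|\tau|\le C$, so the error is bounded by some $\cc E_0$. The region $|\zeta|\le c_2/2$ is covered by a gap form. Therefore
\begin{equation}\label{pos1}
[B\jp q^{-1}E]\le C[\tau_0S|u|^2]+o(1).
\end{equation}

Next take
\[
\theta_1=\frac{B}{\jp q}\,\frac{\tau_+\tau_-}{(\Theta^4+\tau_+^2\tau_-^2)^{1/2}} .
\]
We have $|q'|+|\Theta'|\le C$ and $|(\tau_+\tau_-)'|\le C\sigma|q|\le C\Theta$. Hence $|\theta_1|+|\dot\theta_1|\le CB/\jp q$, and
\[
\theta_1\tau_+\tau_-|u|^2\le-\sJ(\theta_1)+CB\jp q^{-1}E .
\]
On the other hand,
\[
\frac{B\Theta^2}{\jp q}+\theta_1\tau_+\tau_-\ge\frac{B(\Theta^2+|\tau_+\tau_-|)}{2\jp q}
=\frac{B+(|\tau_+|+|\tau_-|)(|q_+|+|q_-|)}{2\jp q}\ge c\jp\tau .
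\]
The last step uses $B+|\tau||q|\ge c(1+|\tau|+|q|)$, which follows from $|\tau|\le CB|q|$ and $|q|\le CB|\tau|$. Thus $[\jp\tau|u|^2]$ is bounded by the right side of \eqref{pos1}. So is $[\jp\tau^{-1}|v|^2]$, because
\[
\sJ(\jp\tau^{-1})\ge\tfrac12\jp\tau^{-1}|v|^2-C\jp\tau|u|^2 .\qedhere
\]
\end{proof}

Lemma \ref{pos} and \eqref{charge} with $\vs$ small give \eqref{goal}. This proves Proposition \ref{semi}.

\section{Uniform estimates for the linearized system}\label{s5}

Let $e^{zX}$ denote composition with the flow of $X$. Fix a nonzero $\chi\in C_c^\infty(\R)$. For a function $u(t)$ with values in a Sobolev space $E$ on $\cO$ or $\Sigma$, and for $|j|\le1$, define
\[
\|u\|_j=\big\|(\ga^2+D_t^2+D_z^2)^{j/2}\big(\chi(z)e^{-\ga t}e^{zX}u\big)\big\|_{L^2(\R^2;E)} .
\]
By the group property, other choices of $\chi$ give equivalent norms, uniformly in $\ga\ge1$. We note three facts.
\begin{enumerate}
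\item[(a)] The norm $\|u\|_0$ is equivalent to $\|e^{-\ga t}u\|_{L^2(\R;E)}$, and $\|\sD u\|_{-1/2}\le C\|u\|_{1/2}$.
\item[(b)] If $B$, $[\p_t,B]$ and $[X,B]$ are bounded, then $B$ is bounded for $\|\cdot\|_{\pm1/2}$. Indeed, $e^{zX}Be^{-zX}$ is Lipschitz in $(t,z)$.
\item[(c)] For large $\ga$ we have $\ga\|u\|_{1/2}\le C\|\Box u\|_{-1/2}$.
\end{enumerate}
The last fact holds because $e^{zX}$ turns $X$ into $\p_z$, and
\begin{equation}\label{wave}
|(\ga+i\tau_0)^2+\tau_1^2|\ge\ga(\ga^2+|\tau|^2)^{1/2}.
\end{equation}
The commutator with $\chi$ is absorbed by (a).

\subsection{The equation on the interface}

We call a family $\sA(t)$, $t\in\R$, of operators on $\Sigma$ \emph{stable} if it equals $C\Lambda$ for large $|t|$ and has the form
\[
\sA=-\sY^2+m(t,y',D)+B_1X+B_2\sY+B_3 .
\]
Here $\sY$ is a real vector field with symbol $i\ell$. The symbol $m$ is real, scalar and homogeneous of degree one, and the $B_i\in\Psi^0$ may be matrices. All of them are smooth in $t$ and independent of $t$ for large $|t|$. Finally we require that
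\begin{equation}\label{stable}
m+\bar\mu+M(\mu+|\ell|+|\vh_*\cdot\xi|)\ge|\xi|/M,
\end{equation}
where $i\al_\pm$ are the symbols of $[\p_t\pm X,\sY]$.

We will use the \emph{truncation}
\begin{equation}\label{trunc}
(\ell,m)\longmapsto\big(\chi_1\ell,\ \chi_1^2m+C(1-\chi_2)|\xi|\big),
\end{equation}
where $0\le\chi_i\le1$, $\chi_1=1$ near the support of $\chi_2$, and $C$ is large. If an inequality such as \eqref{stable} holds on the support of $\chi_2$, then it holds everywhere after truncation.

\begin{proposition}\label{surf}
Let $\sA$ be stable and $E=H^\sigma(\Sigma)$. For every $\vs>0$ there is $\ga_0$ such that
\begin{equation}\label{surfest}
\|u\|_{1/2}\le\vs\|(\Box+\sA)u\|_{-1/2}
\end{equation}
for $\ga\ge\ga_0$ and $e^{-\ga t}u\in H^2(\R;H^{\sigma+2})$. The threshold $\ga_0$ depends only on $\vs,\sigma,M$ and finitely many seminorms of the coefficients.

Moreover, let $g\in C_c^\infty$ be supported in $t\ge0$. Then $(\Box+\sA)u=g$ has a smooth solution supported in $t\ge0$, each of whose derivatives grows at most exponentially.
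\end{proposition}
\begin{proof}
{\bf Step 1.} Reduction to Weyl operators.

Adding $C(\ell^2+(\vh_*\cdot\xi)^2)/|\xi|$ to $m$ only changes the $B_i$. So we may assume that $m+\bar\mu+M\mu\ge|\xi|/M$, with a larger $M$. Put $\phi=\chi(z)e^{-\ga t}\Lambda^\sigma e^{zX}u$. Conjugation by $e^{zX}$ transports $\ell$ and $m$ by the cotangent lift of the flow. They become functions of $(t,z,y',\xi)$ that satisfy the same inequality, with $\al_\pm=-(\p_t\pm\p_z)\ell$ up to a common sign. We truncate them in $z$ outside the support of $\chi$.

Let $Y,W$ be their Weyl quantizations in $y'$, and set
\[
\Box_\ga=(\p_t+\ga)^2-\p_z^2,\qquad \cM=(\ga^2+D_t^2+D_z^2+\Lambda)^{1/2}.
\]
We claim that, for large $\ga$,
\begin{equation}\label{lift}
\|\cM^{1/2}\phi\|+\|\cM^{-1/2}Y\phi\|\le\vs\|\cM^{-1/2}(\Box_\ga+Y^2+W)\phi\|
\end{equation}
in $L^2$. Smooth families of operators in $\Psi^0$ are bounded on $\cM^{\pm1/2}L^2$, uniformly in $\ga$, by interpolation and duality. Hence the terms $\Psi^0\p_z\phi+\Psi^0Y\phi+\Psi^0\phi$ and the commutator with $\chi$ can be absorbed. So \eqref{lift} implies \eqref{surfest}.

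\smallskip
{\bf Step 2.} Localization in frequency.

Let $\sum_\lambda\varphi_\lambda(D_{y'})^2=1$ be a dyadic partition. Define $Y_\lambda,W_\lambda$ by \eqref{trunc}, with $\lambda$ in place of $|\xi|$ and with cutoffs to $|\xi|\sim\lambda$ that equal $1$ near the support of $\varphi_\lambda$. The operators
\[
R_\lambda=Y_\lambda\varphi_\lambda-\varphi_\lambda Y,\qquad W_\lambda\varphi_\lambda-\varphi_\lambda W,\qquad Y_\lambda^2\varphi_\lambda-\varphi_\lambda Y^2-2R_\lambda Y
\]
are uniformly of order zero, and are localized at frequency $\lambda$ up to rapidly decaying errors. Their contributions are square summable and can again be absorbed. So it suffices to prove \eqref{lift} for $Y_\lambda,W_\lambda$ and $\cM_\lambda=(\ga^2+D_t^2+D_z^2+\lambda)^{1/2}$, uniformly in $\lambda$.

With $\ep=\lambda^{-1/2}$, the operator $\ep^2(\Box_\ga+Y_\lambda^2+W_\lambda)$ is the operator $P_\ga$ of Section \ref{s4}, and \eqref{hyp} holds. For $\ep\ga\le1$, $\cM_\lambda$ is comparable to $\ep^{-1}\jp\tau$. Proposition \ref{semi} therefore gives the estimate for one large value $\ga=\ga_1$ and all $\lambda\ge\lambda_0$.

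We extend it to $\ga\ge\ga_1$ by causality. Let $\mathcal S$ be the forward solution operator of $\p_t^2-\p_z^2+Y_\lambda^2+W_\lambda$, which is a bounded perturbation of the wave operator. For large $t$ this equation has a positive conserved energy. So $\mathcal S$ preserves the class of functions that vanish in the past and lie in $e^{\ga t}H^\infty(\R^2;L^2)$ for all $\ga>0$.

Let $\mathcal J=\p_t+(\lambda+D_z^2)^{1/2}$. Its powers $\mathcal J^{\pm1/2}$ are causal and preserve the same class. After conjugation by $e^{\ga t}$, their symbols are comparable in modulus to $\cM_\lambda^{\pm1/2}$. The estimate at $\ga$ thus says that the causal operators
\[
\mathcal J^{1/2}\mathcal S\mathcal J^{1/2},\qquad \mathcal J^{-1/2}Y_\lambda\mathcal S\mathcal J^{1/2}
\]
have small norm on $e^{\ga t}L^2$. For a causal operator, the squared bound at $\ga_1$ also holds on each half-line $t<t_1$. Integrating it against $e^{-2(\ga-\ga_1)t_1}dt_1$ gives the same bound at every $\ga>\ga_1$.

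For $\lambda<\lambda_0$, the operators $Y_\lambda,W_\lambda$ are uniformly bounded, and the estimate follows from \eqref{wave} when $\ga$ is large. This proves \eqref{lift}.

\smallskip
{\bf Step 3.} Existence.

The formal adjoint of $\Box+\sA$, with time reversed, is of the same type, because $\al_+\al_-$ is unchanged. By \eqref{surfest} and the Hahn-Banach theorem, for each $\sigma$ and large $\ga$ there is a solution $u\in e^{\ga t}L^2(\R;H^\sigma)$. By the equation, $e^{-\ga t}u\in H^2(\R;H^{\sigma-2})$.

For large $|t|$ we have $\Box u+C\Lambda u=0$. The usual energy estimate for this equation bounds the growth in either time direction by $e^{C_\sigma|t|}$. If $\ga>C_\sigma$, then $u$ must vanish for $t\ll0$, and so $u$ belongs to the weighted spaces for all larger $\ga$. Now \eqref{surfest} shows that $u$ does not depend on $\sigma$ and $\ga$. Letting $\ga\to\infty$ shows that $u=0$ for $t<0$.
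\end{proof}

\subsection{The coupled system}

Let $\F$ be the space of smooth vector fields on $(-\infty,T_1]\times\overline\cO$ which vanish for $t\le0$ and whose third component vanishes on $y_3=-1$.

\begin{proposition}\label{inv}
For an admissible state, $\Phi'(\eta):\F\to\F$ is invertible. After increasing $d$, its inverse $\mathcal V(\eta)$ satisfies
\begin{equation}\label{tameest}
|\mathcal V(\eta)G|_k\le C_k\big(|G|_{k+d}+|\pi|_{k+d}|G|_d\big),\qquad k\ge0 .
\end{equation}
If $G=0$ for $t\le t_1$, then $\mathcal V(\eta)G=0$ for $t\le t_1$.
\end{proposition}
\begin{proof}
We extend $\pi$ and $G$ in time by a Seeley extension operator. The state remains admissible on a slightly larger interval, with a larger $M$. Choose cutoffs $\chi_1(t),\chi_2(t)$ as in \eqref{trunc}, supported in this interval and equal to $1$ on $[0,T_1]$. In \eqref{sys} we replace $\mathbf B,\mathbf C,\sA$ by $\chi_1\mathbf B$, $\chi_1\mathbf C$ and $\chi_1^2\sA+C(1-\chi_2)\Lambda$. By Lemma \ref{struct} and \eqref{SM}, the new $\sA$ is stable.

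Let $U_k=(Z^\beta U)_{|\beta|\le k}$, and define $G_k$ likewise. We apply $Z^\beta$ to \eqref{sys} and sort the terms by the number of commutators.

A single commutator with $\sA$ has the form $\Psi^1\sY+\Psi^1$, and it acts on $U_{k-1}$. Since $\Psi^1=\Psi^0\p_{y'}+\Psi^0$, it gives terms $\Psi^0\sY U_k+\Psi^0U_k$ in the interface component. We include these in a stable matrix operator $\sA_k$. A single commutator with $\Box$ gives smooth multiples of $\sD U_k$. We include these in a tame operator $\mathbf B_k$, together with $\mathbf B\sD Z^\beta U$. The bounds needed for $\sA_k$ and $\mathbf B_k$ depend only on $k$ and $M$.

The remaining terms containing $U$ have at least two commutators on the second order operator $\mathbf P$, or at least one on the first order operator $\mathbf B\sD$. They involve at most $k$ derivatives $Z$ of $U$, and Lemma \ref{tame} applies. After raising $r$ we obtain
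\begin{gather*}
\mathrm{diag}(\Box,\Box+\sA_k)U_k=\mathbf B_k\sD U_k+\mathbf F_k,\\
\|\mathbf F_k\|_0\le C_k\sum_{i=0}^k\fn_i\big(\|U_{k-i}\|_0+\|G_{k-i}\|_0\big).
\end{gather*}
By (a)--(c) and Proposition \ref{surf} with $\sigma=1/2$, for $\ga\ge\ga_0(\vs,k,M)$ we have
\begin{equation}\label{apri}
\|U_k\|_{1/2}\le\vs\Big(\|U_k\|_{1/2}+\sum_{i=0}^k\fn_i\big(\|U_{k-i}\|_0+\|G_{k-i}\|_0\big)\Big).
\end{equation}
We absorb the top order terms and use induction on $k$, together with $\fn_i\fn_j\le C\fn_{i+j}$. This gives
\begin{equation}\label{conormal}
\|U_k\|_0\le C_k\sum_{i=0}^k\fn_i\|G_{k-i}\|_0 .
\end{equation}

To construct a solution, we iterate $\mathbf PU^{n+1}=\mathbf B\sD U^n+\mathbf CG$, starting from $U^0=0$. The right sides are smooth, compactly supported, and vanish for $t\le0$. So each step can be solved by Proposition \ref{surf} and by integration along $\p_t\pm X$. The argument leading to \eqref{apri} shows that, for each $k$, the iteration contracts in $\|U_k\|_{1/2}$ when $\ga$ is large. The limit solves \eqref{sys}, vanishes for $t\le0$ and satisfies \eqref{conormal}. In particular, $\psi$ is smooth and obeys a bound of the form \eqref{tameest}.

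It remains to estimate the normal derivatives of $\vw=\vv+\mathcal E\psi$. Once $\psi$ is known, \eqref{lin1} is a system of transport equations for $\big(\vw,(\p_t+X)\vw,(\p_t-X)\vw\big)$ along fields tangent to $\p\cO$. Its source is $G-\nabla\cH\mathcal A\psi$, and it is coupled through $\mathcal B$. For the norms $|\!|\!|\cdot|\!|\!|_k=\sum_{i+j\le k}\|\p_t^i\cdot\|_{H^{j+1}(\cO)}$, elliptic regularity gives
\[
|\!|\!|\mathcal B\mathbf y|\!|\!|_k\le C_k\sum_{i=0}^k\fn_i|\!|\!|\mathbf y|\!|\!|_{k-i}.
\]
The energy method and Gronwall's inequality show that $\vw$ is smooth. With Sobolev embedding and interpolation they give \eqref{tameest}. By the end of Section \ref{s3}, $\vw\in\F$ and $\Phi'(\eta)\vw=G$.

Finally, suppose that $\vw\in\F$ and $\Phi'(\eta)\vw=0$ for $t\le t_1$. Extend the corresponding $U$ with compact support. Then $\mathbf PU-\mathbf B\sD U$ is supported in $t\ge t_1$. The estimate with $k=0$ and $\ga\to\infty$ gives $U=0$ for $t\le t_1$. This proves injectivity and the last assertion.
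\end{proof}

\section{Construction and convergence of the iteration}\label{s6}

In this section the data of \eqref{Phi} are smooth. They satisfy the boundary conditions and the conditions on $\hJ$ in \eqref{comp}, but the initial fields need not be divergence free.

\begin{proposition}\label{NM}
Let $s_0$ be a large absolute integer, and fix data in $H^{s_0}$ as in Theorem \ref{main}. There are $T>0$ and an $H^{s_0}$ neighborhood of these data such that, for all smooth data in it, \eqref{Phi} has a smooth solution on $[0,T]$. The solutions are admissible with a common constant. Each norm $|\eta|_k$ is bounded in terms of a finite Sobolev norm of the data.
\end{proposition}
\begin{proof}
{\bf Step 1.} The approximate solution.

Equation \eqref{Phi} expresses $\p_t^2\eta$ in terms of $t,\eta,\p_t\eta$. It therefore determines the Taylor coefficients $\eta_j=\p_t^j\eta(0)$. Let $\chi=1$ on $[-1,1]$ be a cutoff supported in $[-2,2]$, and put
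\[
\eta^a=\eta_0+t\eta_1+\sum_{j\ge2}\frac{t^j}{j!}\,\chi(t/\epsilon_j)\,\eta_j,\qquad \epsilon_j=\frac{c_j}{1+|\eta_j|_j}.
\]
The constants $c_j$ are chosen so that the $j$th term has $C^{j-1}$ norm at most $2^{-j}$. Then $\Phi(\eta^a)\in\F$, and each $|\eta^a|_k$ is bounded in terms of a finite Sobolev norm of the data.

Condition (S) is open. So we can fix $T_1$ and $c>0$, uniformly in a neighborhood of the data, such that $\eta^a+v$ is admissible on $[0,T_1]$ whenever $v\in\F$ and $|v|_{2d}\le c$. Set
\[
\mathcal F(v)=\Phi(\eta^a+v)-\big(1-\chi(t/T)\big)\Phi(\eta^a).
\]
A zero of $\mathcal F$ solves \eqref{Phi} on $[0,T]$. Since $\Phi(\eta^a)$ is flat at $t=0$, the norms $|\mathcal F(0)|_k$ are bounded uniformly in $T$, and $|\mathcal F(0)|_d\le CT$.

\smallskip
{\bf Step 2.} The iteration.

We use Moser's scheme in the form given in \cite{SR}. There are smoothing operators $S_\theta$ on $\F$ with
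\[
|S_\theta v|_{k+i}\le C\theta^i|v|_k,\qquad |v-S_\theta v|_k\le C\theta^{-i}|v|_{k+i}.
\]
To construct them, extend $v$ across $t=T_1$ and $\p\cO$. Convolve with a rescaled Schwartz kernel of integral one which is supported in $t\ge0$ and whose higher moments vanish. Then subtract from the third component its value on $y_3=-1$.

Let $\theta_n=\theta_0^{(3/2)^n}$, $v_0=0$, and
\[
e_n=\mathcal F(v_n),\qquad w_n=\mathcal V(\eta^a+v_n)e_n,\qquad v_{n+1}=v_n-S_{\theta_n}w_n .
\]
We prove by induction that
\begin{equation}\label{ind}
|v_n|_{2d}\le c,\qquad |e_n|_d\le\theta_n^{-10d}.
\end{equation}
Given $\theta_0$, this holds for $n=0$ if $T$ is small. Assume that it holds up to $n$. By \eqref{Phiest} and \eqref{tameest}, $|w_n|_0\le C|e_n|_d$ and $|w_n|_k\le C_k(1+|v_n|_{k+2d})$. Hence
\[
1+|v_{n+1}|_{k+2d}\le C_k\theta_n^{2d}(1+|v_n|_{k+2d}).
\]
Since $\prod_{i<n}\theta_i\le\theta_n^2$, it follows that $|w_n|_k\le C_k^{n+1}\theta_n^{4d}$.

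We also have $|S_{\theta_n}w_n|_{2d}\le C\theta_n^{-8d}$, which gives the first bound in \eqref{ind} for $n+1$ when $\theta_0$ is large. Taylor's formula gives
\[
|e_{n+1}|_d\le C|S_{\theta_n}w_n|_{2d}^2+C|w_n-S_{\theta_n}w_n|_{2d}\le C\theta_n^{-16d}+C\theta_n^{-20d}|w_n|_{22d}.
\]
The right side is at most $C^{n+1}\theta_n^{-16d}\le\theta_{n+1}^{-10d}$ for large $\theta_0$. This proves \eqref{ind}. The choice of $\theta_0$ and $T$ involves only a fixed norm of the data.

Interpolating between $|w_n|_0$ and $|w_n|_{2k}$, we get $|v_{n+1}-v_n|_k\le C_k^{n+1}\theta_n^{-3d}$. So $v_n$ converges in every $C^k$ to a zero of $\mathcal F$, with the stated bounds.
\end{proof}

\section{From the limit system to the plasma-vacuum interface system}\label{s7}

We now finish the proof of Theorem \ref{main}.

\smallskip
{\bf Step 1.} Data of finite regularity.

Approximate $(f_0,\vu_0\circ\eta_0,\vh_*,\hJ)$ by smooth data which satisfy the boundary conditions and the conditions on $\hJ$. If $s(k)$ is large, Proposition \ref{NM} gives solutions on a common interval $[0,T]$ which are bounded in $C^{k+d+1}$. The time $T$ does not depend on $k$. A subsequence converges in $C^{k+d}$ to a solution $\eta$ of \eqref{Phi} that satisfies \eqref{SM}. The corresponding $f,\vu,\vh,\hh$ are of class $C^k$.

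\smallskip
{\bf Step 2.} The divergence constraints.

Let $\jmath=\log(\det\nabla_y\eta/\det\nabla_y\eta_0)$. Then $\p_t\jmath=\dv\vu$. Since $\dv\vh_0=0$, we also have $X\jmath=\dv\vh$. Differentiating once more and using \eqref{Phi} and \eqref{pres}, we find
\[
\Box\jmath=\dv(\Box\eta)-\tr(\nabla\vu)^2+\tr(\nabla\vh)^2=0 .
\]
As $\jmath=\p_t\jmath=0$ at $t=0$, we conclude that $\jmath=0$ and $\dv\vu=\dv\vh=0$.

The momentum equation is \eqref{Phi}, and the induction equation is $\p_tX\eta=X\p_t\eta$. The boundary conditions follow from the definition of a state. Thus \eqref{mhd}--\eqref{ic} holds.

\smallskip
{\bf Step 3.} Uniqueness.

Let $\tilde\eta$ be the flow of a second $C^{k_0}$ solution. It also solves \eqref{Phi}. If $k_0$ is large, then $\vw=\tilde\eta-\eta$ vanishes to order $4d+1$ at $t=0$. We extend it by zero to $t<0$.

Let $t_1$ be the last time up to which $\vw$ vanishes, and suppose that $t_1<T$. We take norms over $(-\infty,t_2]$, with $t_2>t_1$ close to $t_1$. By \eqref{tameest} and the causality in Proposition \ref{inv},
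\[
|\vw|_0\le C|\Phi'(\eta)\vw|_d,
\]
with $C$ independent of $t_2$. This estimate extends to the present regularity by approximation. Taylor's formula, \eqref{Phiest} and interpolation now give
\[
|\vw|_0\le C|\vw|_{2d}^2\le C|\vw|_0|\vw|_{4d}.
\]
Since $|\vw|_{4d}\to0$ as $t_2\downarrow t_1$, the function $\vw$ vanishes beyond $t_1$. This is a contradiction.

\smallskip
{\bf Step 4.} Continuous dependence.

If a sequence of data converges in $H^{s(k)}$, the flows are bounded in $C^{k+d}$. Every subsequential limit solves the limiting problem. By Step 3, the whole sequence converges in $C^{k+d-1}$. Hence, for $d$ large, the solutions converge in $C^k$ in the Lagrangian coordinate. This completes the proof of Theorem \ref{main}. \qed

\end{document}
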